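\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\PCSP}{\operatorname{PCSP}}
\newcommand{\NAE}{\operatorname{NAE}}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\B}{\{\pm1\}}
\newcommand{\Ps}{P_{\mathrm{star}}}
\newcommand{\Ph}{P_{\mathrm{hyp}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Boolean Promise Constraint Satisfaction beyond BLP+AIP:\\
New Tractable Cases and the Power of Singleton Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

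\begin{abstract}
The known tractable Boolean promise CSPs are all solved by BLP+AIP, an algorithm which combines a linear program with a system of integer equations. Brakensiek and Guruswami asked whether any tractable Boolean promise CSP escapes it. We show that one does: an explicit hypergraph $2$-coloring problem is solvable in polynomial time but has no block-symmetric polymorphisms of large width. We also give a Boolean predicate which has a nontrivial tractable relaxation, although BLP+AIP solves none of its nontrivial relaxations. This refutes a characterization of useful promises suggested by Austrin, H\aa stad and Martinsson.

\smallskip
We then determine what singleton algorithms add to BLP+AIP on the Boolean domain. The CLAP algorithm adds nothing. The fully iterated singleton version of BLP+AIP adds exactly one test: each variable must take a Boolean value in some integer solution. We characterize the resulting algorithm by polymorphisms. The proofs rest on a Ramsey-theoretic method for symmetrizing Boolean polymorphisms. The Boolean dichotomy itself remains open, and we propose a corrected criterion for it.
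\end{abstract}

\section{Introduction}

A Boolean promise constraint satisfaction problem, $\PCSP(\Gamma)$, is given by a finite set $\Gamma$ of pairs of relations $P\subseteq Q\subseteq\B^k$. An instance is a list of constraints, each applying one pair to a tuple of variables. One must tell instances that are satisfiable with the strict relations $P$ from instances that are unsatisfiable even with the weak relations $Q$. When $P=Q$ throughout, Schaefer's theorem~\cite{Sch} says that the problem is in $\mathsf P$ or $\mathsf{NP}$-hard.

Building on Austrin, Guruswami and H\aa stad~\cite{AGH}, Brakensiek and Guruswami~\cite{BG} extended this dichotomy to symmetric promise relations with negations. Ficak, Kozik, Ol\v s\'ak and Stankiewicz~\cite{FKOS} removed the need for negations. Brakensiek, Guruswami, Wrochna and \v Zivn\'y~\cite{BGWZ} then showed that a single algorithm, BLP+AIP, covers all of these tractable cases. It works precisely when $\Gamma$ has block-symmetric polymorphisms with arbitrarily large blocks. That condition is therefore the natural candidate for the dividing line in a Boolean dichotomy.

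\begin{ques}[{\cite[Section 1.2]{BG}; see also \cite{AHM}}]\label{q}
Is every polynomial-time solvable Boolean PCSP solved by BLP+AIP?
\end{ques}

The answer is no, as the following two relations show. We write $\one$ for the all-ones vector and $\NAE_k=\B^k\setminus\{\one,-\one\}$.

\smallskip\noindent\textbf{\emph{Stars.}} Index $21$ coordinates by the edges of $K_7$. For a vertex $v$, let $a_v$ be $-1$ on the edges at $v$ and $+1$ on the others. Let $\Ps=\{\pm a_v\}$, a set of $14$ tuples. Then $\PCSP(\Ps,\NAE_{21})$ asks us to $2$-color a hypergraph, given that some coloring splits each hyperedge into a star and its complement.

\smallskip\noindent\textbf{\emph{Hyperplanes.}} Index $81$ coordinates by the points of $\F_3^4$. For an affine hyperplane $H$, let $a_H$ be $-1$ on $H$ and $+1$ elsewhere. Let $\Ph=\{\pm a_H\}$.

\begin{thm}[Main]\label{thm:star}
The decision and search versions of $\PCSP(\Ps,\NAE_{21})$ are solvable in polynomial time, even with negations and constants. Even without negations and constants, the problem is solved neither by BLP+AIP nor by the CLAP algorithm of~\cite{CZ}.
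\end{thm}

Austrin, H\aa stad and Martinsson~\cite{AHM} call a predicate $P$ \emph{promise-useful} if $\PCSP(P,Q)$, with negations and constants, is tractable for some $Q\ne\B^k$. They show that $P$ is useful if it implies a weighted majority or a parity constraint, and they raise the possibility that these are the only useful predicates. The second example rules this out.

\begin{thm}\label{thm:hyp}
The predicate $\Ph$ is promise-useful. It implies no nontrivial parity constraint and no inequality $\ip wa\ge0$ with $w\neq0$. For no $Q\ne\B^{81}$ does BLP+AIP or CLAP solve $\PCSP(\Ph,Q)$ with negations.
\end{thm}

We next ask what should replace BLP+AIP. The standard way to strengthen a relaxation is to pass to its \emph{singleton} version: fix a constraint to a tuple, delete the tuple if the relaxation becomes infeasible, and repeat until nothing changes. CLAP does this with the linear program only. Zhuk~\cite{ZhukS} studies the version that does it with all of BLP+AIP. On larger domains CLAP is already strictly stronger than BLP+AIP~\cite{CZ}.

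On the Boolean domain almost all of this machinery is redundant. Let \emph{anchored BLP+AIP} be the algorithm that runs BLP+AIP and then checks, for each variable separately, that some integer solution gives it the value $+1$ or $-1$. It solves one linear program and deletes nothing afterwards. Formal definitions are in Section~\ref{sec:prelim}.

\begin{thm}\label{thm:clap}
CLAP solves a Boolean PCSP if and only if BLP+AIP does.
\end{thm}

\begin{thm}\label{thm:anchor}
For every Boolean $\Gamma$ the following are equivalent.
\begin{enumerate}
\item[a)] Singleton BLP+AIP solves $\PCSP(\Gamma)$.
\item[b)] Anchored BLP+AIP solves $\PCSP(\Gamma)$.
\item[c)] $\Gamma$ has an $(m,L)$-anchored polymorphism for all $m,L\ge1$.
\end{enumerate}
\end{thm}

Anchored BLP+AIP solves both tractable problems above. So, ordered by the Boolean PCSPs that they solve,
\[
\text{BLP+AIP}\;=\;\text{CLAP}\;<\;\text{anchored BLP+AIP}\;=\;\text{singleton BLP+AIP}.
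\]

\subsection{Proof Overview}

The seven stars sum to $3\cdot\one$. Because of this, the integer equations of BLP+AIP can always be satisfied by giving every variable the value $3$. Modulo $3$ this solution is zero, whereas a genuine solution is nonzero everywhere. On the other hand, every nonzero vector in the $\F_3$-span of the stars has entries of both signs. Hence any nonzero solution modulo $3$ properly colors all the hyperedges that it touches. We fix those variables and repeat on the rest.

For Theorems~\ref{thm:clap} and~\ref{thm:anchor}, we show that a correct singleton algorithm yields one polymorphism for each long word of relaxed solutions, provided that the word contains every dictator. The dictators destroy symmetry, and we must hide them. The theorems of Ramsey and van der Waerden let us hide a relaxed solution that takes at most one new value on each orbit of inputs. We then move from symmetric solutions to the dictators in steps of this kind. This is where the Boolean domain is essential, since a dictator takes only two values.

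\subsection{Is There a Dichotomy?}

We prove no new hardness results, and we do not settle the Boolean dichotomy. Our results show that block symmetry cannot be its criterion unless $\mathsf P=\mathsf{NP}$, and they suggest a replacement.

\begin{conj}
Every Boolean PCSP is solved by anchored BLP+AIP or is $\mathsf{NP}$-hard.
\end{conj}

We do not know whether higher levels of the LP and affine hierarchies solve further Boolean PCSPs. Reductions to tractable finite-domain CSPs cannot replace the new test; see the remark at the end of Section~\ref{sec:limits}.

\subsection{Earlier Work}

Over larger domains, tractable problems that escape BLP+AIP are well known~\cite{BGWZ,CZ,LP,ZhukS}. The closest work to Theorem~\ref{thm:star} is that of Nakajima, Verwimp and \v Zivn\'y~\cite{NVZ}. They color hypergraphs by repeatedly finding a nonzero solution over an Abelian group and removing its support, and they show that BLP+AIP fails on their non-Boolean templates. The algorithm of Section~\ref{sec:elim} is this procedure, applied to a linear code in place of one equation. It is also a modular version of Kullmann's linear autarkies~\cite{Kul}. What is new in Theorems~\ref{thm:star} and~\ref{thm:hyp} is that the procedure goes beyond BLP+AIP on the Boolean domain.

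Zhuk~\cite{ZhukS} characterized singleton algorithms on all finite domains by \emph{palette symmetric} polymorphisms. He used the Hales--Jewett theorem to hide dictators in the matrices introduced by Ciardo and \v Zivn\'y~\cite{CZ}. Section~\ref{sec:single} follows this outline. Palette symmetry applies only to inputs in which every value that occurs fills an entire block. The step-by-step method of Section~\ref{sec:ramsey} gives symmetry on many more inputs, and this is what makes the algorithms collapse.

\subsection{Organization}

Section~\ref{sec:prelim} contains the definitions. Section~\ref{sec:alg} gives the algorithms, and Section~\ref{sec:limits} shows that BLP+AIP fails on the two examples. Section~\ref{sec:ramsey} develops the symmetrization method. Section~\ref{sec:single} uses it to prove Theorems~\ref{thm:clap} and~\ref{thm:anchor}.

\section{Promise CSPs and Their Relaxations}\label{sec:prelim}

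We assume that each strict relation is nonempty and that each variable occurs in a constraint. An instance is \emph{weakly satisfiable} if it can be satisfied with the weak relations. The search problem asks for such an assignment, given that the strict relations can be satisfied. We say that $\Gamma$ has \emph{negations} if it contains $(\NAE_2,\NAE_2)$, and \emph{constants} if it contains $(\{b\},\{b\})$ for $b=\pm1$.

\subsection{Polymorphisms}

A function $f:\B^N\to\B$ is a \emph{polymorphism} of $\Gamma$ if the following holds for each $(P,Q)\in\Gamma$: whenever a $k\times N$ matrix has all its columns in $P$, applying $f$ to its rows gives a tuple in $Q$. If $\Gamma$ has negations, then every polymorphism satisfies $f(-x)=-f(x)$.

Given $m,L\ge1$, split $N=m(2L+1)$ coordinates into blocks $A_1,B_1,\dots,A_m,B_m$ with $|A_j|=L+1$ and $|B_j|=L$. Let $G$ be the group of permutations that preserve every block. Two inputs lie in the same $G$-orbit exactly when they have the same sum on each block. Let $\zeta_j\in\mathbb Z^N$ be $+1$ on $A_j$, $-1$ on $B_j$, and $0$ elsewhere.

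\begin{df}
An input $x\in\B^N$ is \emph{anchored} if $\ip{\zeta_j}x\in\B$ for some $j$. A function is \emph{$(m,L)$-anchored} if it is constant on the $G$-orbit of each anchored input. When $m=1$, a function is \emph{$(L+1,L)$-block-symmetric} if it is constant on every $G$-orbit.
\end{df}

\subsection{Relaxations}

A \emph{relaxed solution} $(q,z)$ of an instance assigns two vectors to each constraint $C$, both indexed by its strict relation $P$. These are a rational probability vector $q_C$ and an integer vector $z_C$ with sum $1$, where $z_C(a)=0$ whenever $q_C(a)=0$. There must also be numbers $q(v),z(v)$ such that
\[
\sum_{a\in P}q_C(a)\,a_i=q(v)\qquad\text{and}\qquad\sum_{a\in P}z_C(a)\,a_i=z(v)
\]
whenever $v$ is the $i$th variable of $C$. An \emph{LP solution} consists of $q$ alone. We consider four algorithms.

\begin{itemize}
\item \emph{BLP+AIP} accepts if a relaxed solution exists.
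\item \emph{Anchored BLP+AIP} accepts if for each variable $v$ some relaxed solution has $z(v)\in\B$.
\item \emph{Singleton BLP+AIP} keeps a list of tuples for each constraint $C$, initially all of $P$. It repeatedly deletes a tuple $a$ from the list of $C$ if no relaxed solution supported on the current lists has $q_C(a)=1$. It accepts if no list becomes empty. This is $\mathrm{CSingl}(\mathrm{BLP}+\mathrm{AIP})$ in~\cite{ZhukS}.
\item \emph{CLAP} performs the same deletions using LP solutions. It then accepts if, for some $C$ and $a$, a relaxed solution supported on the final lists has $q_C(a)=1$.
\end{itemize}

All four run in polynomial time. For the second, compute an LP solution of maximal support as in~\cite{BGWZ}, and solve two integer linear systems for each variable. All four accept every satisfiable instance. An algorithm \emph{solves} $\PCSP(\Gamma)$ if every instance that it accepts is weakly satisfiable.

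\begin{thm}[\cite{BGWZ}]\label{thm:bgwz}
BLP+AIP solves $\PCSP(\Gamma)$ if and only if $\Gamma$ has an $(L+1,L)$-block-symmetric polymorphism for every $L\geq1$. This holds if and only if, for every $w$, some polymorphism is symmetric within each block of a partition of its coordinates into blocks of size at least $w$.
\end{thm}

\section{Efficient Algorithms}\label{sec:alg}

\subsection{Elimination Modulo Three}\label{sec:elim}

We identify $\B$ with the nonzero elements of $\F_3$.

\begin{df}
A relation $P\subseteq\B^k$ is \emph{split} if every nonzero vector in its linear span over $\F_3$ has an entry $+1$ and an entry $-1$.
\end{df}

The span is closed under negation, so it is enough that each nonzero vector in it has an entry $-1$. Note that $\NAE_2$ is split.

\begin{lem}\label{lem:elim}
Let $\Gamma$ consist of constants and of pairs $(P,\NAE_k)$ with $P$ split. Then the decision and search versions of $\PCSP(\Gamma)$ are solvable in polynomial time. Moreover, anchored BLP+AIP solves $\PCSP(\Gamma)$.
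\end{lem}

\begin{proof}
Let $U$ be the set of unassigned variables, initially all of them. A constraint is \emph{live} if all its variables lie in $U$. While $U$ is nonempty, do the following.
\begin{itemize}
\item Use Gaussian elimination to find a nonzero $y\in\F_3^U$ which satisfies the live constants and sends each other live constraint into the span of its strict relation. If there is none, reject.
\item Assign the value $y_v$ to every $v$ with $y_v\ne0$, and remove these variables from $U$.
\end{itemize}
Each round removes a variable, so this takes polynomial time.

Suppose that the procedure does not reject. The constants are satisfied in the first round. Any other constraint ceases to be live in some round, and in that round $y$ sends it to a nonzero vector of the span. Two of its variables therefore receive opposite values, which never change. So the final assignment satisfies all weak constraints.

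Now suppose that anchored BLP+AIP accepts, as it does on every satisfiable instance. In any round, pick $v\in U$ and a relaxed solution with $z(v)\in\B$. On each constraint, the values of $z$ form an integer combination of strict tuples with coefficients summing to $1$. Hence $z$, reduced modulo $3$ and restricted to $U$, is a valid choice of $y$. So the procedure does not reject, which proves both statements.
\end{proof}

\subsection{Stars and Hyperplanes}

\begin{lem}\label{lem:star}
The relation $\Ps$ is split.
\end{lem}

\begin{proof}
Work over $\F_3$, and let $w=\sum_vc_va_v$. Each edge lies in two of the seven stars, so $\sum_va_v=(5-2)\one=0$. Since $7=1$ in $\F_3$, we may shift all the $c_v$ by a constant so that $\sum_vc_v=0$. The entry of $w$ at the edge $uv$ is then $-2(c_u+c_v)=c_u+c_v$.

Suppose that no entry is $-1$. Then at most one $c_v$ equals $1$, and the values $0$ and $-1$ do not both occur among the $c_v$. Up to order, $c$ is one of
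\[
(0,\dots,0),\qquad(1,0,\dots,0),\qquad(-1,\dots,-1),\qquad(1,-1,\dots,-1).
\]
These have sums $0,1,-1,1$ respectively. So $c=0$ and $w=0$.
\end{proof}

\begin{lem}\label{lem:hyp}
There is $s\in\B^{81}$ such that $s\cdot\Ph=\{s\cdot a:a\in\Ph\}$ is split, where the product is coordinatewise.
\end{lem}

\begin{proof}
If $H$ is the zero set of an affine function $\ell$, then $a_H=2\ell^2-1$ over $\F_3$. So the span of $\Ph$ consists of polynomials of degree at most $2$ in four variables. There are $3^{15}<2^{24}$ such polynomials. By the Schwartz--Zippel lemma, each nonzero one is nonzero at $27$ or more points. For a nonzero $w$ in the span and a uniformly random $s$, the vector $s\cdot w$ thus has no entry $-1$ with probability at most $2^{-27}$. A union bound finishes the proof.
\end{proof}

\subsection{Rounding with Anchored Polymorphisms}

The next argument adapts the rounding procedure of~\cite{BGWZ}.

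\begin{lem}\label{lem:round}
If $\Gamma$ has an $(m,L)$-anchored polymorphism for all $m$ and $L$, then anchored BLP+AIP solves $\PCSP(\Gamma)$.
\end{lem}

\begin{proof}
Consider an accepted instance with variables $v_1,\dots,v_m$, and relaxed solutions $(q^j,z^j)$ with $z^j(v_j)\in\B$. Choose $L$ so that every $Lq^j_C(a)$ is an integer and is at least $|z^j_C(a)|$. This is possible by the support condition. Let $f$ be an $(m,L)$-anchored polymorphism.

For each constraint $C$, form a matrix in which the tuple $a$ appears as $Lq^j_C(a)+z^j_C(a)$ columns of $A_j$ and as $Lq^j_C(a)$ columns of $B_j$. A row belonging to the variable $v$ has sum $Lq^j(v)+z^j(v)$ on $A_j$ and sum $Lq^j(v)$ on $B_j$. So all rows belonging to $v$, over all constraints, lie in one orbit. If $v=v_j$, their inner product with $\zeta_j$ is $z^j(v_j)\in\B$, so they are anchored. Hence $f$ takes a single value on them, and we assign this value to $v$. Since $f$ is a polymorphism, every weak constraint is satisfied.
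\end{proof}

\section{The Limits of BLP+AIP}\label{sec:limits}

\begin{lem}\label{lem:obstruct}
Let $(P,Q)\in\Gamma$ with $P=-P$, and let $s\in\B^k\setminus Q$. Suppose that an odd number $t$ of tuples of $P$, with repetitions allowed, sum to a multiple of $s$. Suppose also that either $Q=\NAE_k$ or $\Gamma$ has negations. Then $\Gamma$ has no $(L+1,L)$-block-symmetric polymorphism with $L\ge t$.
\end{lem}

\begin{proof}
Let $f$ be such a polymorphism. One of its blocks has odd size, which is at least $t$. Build a matrix $M$ by placing the $t$ given tuples in that block, and filling the remaining columns of both blocks with pairs $a,-a$ from $P$. If $M_i$ denotes the $i$th row, then all the vectors $s_iM_i$ have the same block sums.

If $Q=\NAE_k$, then $s=\pm\one$. So $f$ takes the same value on all rows, a contradiction. If $\Gamma$ has negations, then $f(M_i)=\varepsilon s_i$ for a sign $\varepsilon$ independent of $i$. Then $f$ maps either $M$ or $-M$ to $s\notin Q$, again a contradiction.
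\end{proof}

The statements about CLAP in the next two proofs follow from those about BLP+AIP by Theorem~\ref{thm:clap}, whose proof is independent of this section.

\begin{proof}[Proof of Theorem~\ref{thm:star}]
Tractability follows from Lemmas~\ref{lem:elim} and~\ref{lem:star}. The seven tuples $a_v$ sum to $3\cdot\one$ over the integers. So BLP+AIP fails, by Lemma~\ref{lem:obstruct} and Theorem~\ref{thm:bgwz}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
Take $s$ from Lemma~\ref{lem:hyp}, and let $Q=\B^{81}\setminus\{s,-s\}$. After some variables are negated, a constraint of type $(\Ph,Q)$ becomes one of type $(s\cdot\Ph,\NAE_{81})$. So $\Ph$ is useful by Lemma~\ref{lem:elim}.

For the other claims, we show that
\begin{equation}\label{eq:odd}
\text{for every $s\in\B^{81}$, the vector $27s$ is a sum of an odd number of tuples of $\Ph$.}
\end{equation}
The tuples of three parallel hyperplanes sum to $\one$. A point $x$ lies on $40$ hyperplanes, and any other point lies on $13$ of those. Thus $\sum_{H\ni x}a_H=14\cdot\one-54e_x$, where $e_x$ is the unit vector at $x$. As $\Ph=-\Ph$, each of $\pm54e_x$ is a sum of $42+40$ tuples, an even number. The vector $27\cdot\one$ is a sum of $81$ tuples. Subtracting $54e_x$ for each $x$ with $s_x=-1$ gives~\eqref{eq:odd}.

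Any $Q\ne\B^{81}$ omits some $s$, so BLP+AIP fails by Lemma~\ref{lem:obstruct} and Theorem~\ref{thm:bgwz}.

If $\ip wa\ge0$ on $\Ph$, then $\ip wa=0$ on $\Ph$, because $\Ph=-\Ph$. Now~\eqref{eq:odd} gives $w=0$.

Finally, suppose that $\prod_{x\in S}a(x)$ is constant on $\Ph$ for a nonempty set $S$. Then $\sum_{x\in S}a(x)$ has a constant residue $\kappa$ modulo $4$, and $\kappa\equiv-\kappa$. So every sum of an odd number of tuples also has residue $\kappa$ on $S$. But changing one sign of $s$ inside $S$ changes the sum of $27s$ over $S$ by $54\not\equiv0\pmod 4$. This contradicts~\eqref{eq:odd}.
\end{proof}

\begin{rem}
Unless $\mathsf P=\mathsf{NP}$, every tractable finite-domain CSP has polymorphisms of infinitely many arities that are symmetric on all two-element sets~\cite{ZhukXY}. If such a CSP lay homomorphically between the strict and weak sides of a Boolean $\Gamma$, then $\Gamma$ would have infinitely many symmetric polymorphisms, and BLP+AIP would solve it. So the tractability of our examples is not explained by any finite-domain CSP in this way.
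\end{rem}

\section{Symmetrizing Boolean Polymorphisms}\label{sec:ramsey}

Fix $m$ and $L$, and let $N$, $G$ and $\zeta_j$ be as in Section~\ref{sec:prelim}. Let $u$ be the uniform probability vector on $[N]$, and let $e_i$ be the $i$th unit vector. We treat two settings in parallel.
\begin{itemize}
\item In the \emph{linear setting}, a \emph{point} $\sigma$ is a rational probability vector $q$ on $[N]$. Its value at $x\in\B^N$ is $\sigma(x)=\ip qx$. An \emph{orbit} is any $G$-orbit in $\B^N$. We put $\tau_0=u$, and we call $e_1,\dots,e_N$ the \emph{dictators}.
\item In the \emph{mixed setting}, a point is a pair $\sigma=(q,z)$. Here $q$ is as before, and $z\in\mathbb Z^N$ has sum $1$ and support inside that of $q$. Its value is $\sigma(x)=(\ip qx,\ip zx)$. An orbit is a $G$-orbit of anchored inputs. We put $\tau_0=(u,\zeta_1)$, and the dictators are the points $(e_i,e_i)$.
\end{itemize}
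The group $G$ acts on points by permuting coordinates. A $G$-invariant point or vector $\sigma$, such as $\tau_0$, takes a single value $\sigma(O)$ on each orbit $O$.

\begin{df}
A \emph{chain} is a sequence of points $\tau_0,\tau_1,\dots,\tau_T$ in which each $\tau_t$ with $t\ge 1$ takes, on each orbit, at most one value that no earlier point takes on that orbit. A point is \emph{reachable} if it lies in a chain. A value is \emph{neutral} on an orbit if some reachable point takes it there.
\end{df}

Chains can be concatenated. This gives the rule that we use repeatedly:
\begin{equation}\label{eq:rule}
\text{a point with at most one non-neutral value on each orbit is reachable.}
\end{equation}
In particular, all invariant points are reachable.

\subsection{Reaching the Dictators}

\begin{lem}\label{lem:reach}
In both settings, every dictator is reachable.
\end{lem}

\begin{proof}
We write the proof in the mixed setting. For the linear setting, erase all second components and skip Step~2. On the orbits $\{\one\}$ and $\{-\one\}$ all points agree with $\tau_0$, so below $O$ ranges over the other orbits. All numerical parameters are rational.

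\smallskip
\textbf{Step 1.} \emph{For each $j$ and each $-1<\rho<1$, the value $(\rho,\zeta_j(O))$ is neutral on $O$.}

Since $L$ and $L+1$ are coprime, a nonconstant input cannot have the same average on all blocks. So $q\mapsto q(O)$ is not constant on the invariant probability vectors. Avoiding finitely many hyperplanes, choose an invariant probability vector $u'$ of full support with $u'(O)\ne u(O)$ for every $O$. Let $I_O$ be the closed interval between $u(O)$ and $u'(O)$. Choose $0<\gamma<1$ so that each $I_O$ has length at least $2\gamma$. For $0\le t<1$, put
\[
J_O(t)=(1-t)I_O+t[-1,1].
\]
This interval contains $I_O$ and has length at least $2t'$, where $t'=t+(1-t)\gamma$.

Call $t$ \emph{good} if $(\rho,\zeta_j(O))$ is neutral on $O$ for all $O$ and all $\rho\in J_O(t)$. The invariant points $(q,\zeta_j)$, with $q$ on the segment from $u$ to $u'$, show that $0$ is good.

Suppose that $t$ is good. For $q$ on this segment, $0\le s\le t'$ and $i\in[N]$, consider the point
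\[
\bigl((1-s)q+se_i,\ \zeta_j\bigr).
\]
On $O$, its first component takes only the values $(1-s)q(O)\pm s$. These are the endpoints of an interval of length $2s$ that contains $q(O)\in J_O(t)$. As $J_O(t)$ has length at least $2s$, it contains one of the endpoints. So the point is reachable by~\eqref{eq:rule}. Inputs in $O$ have coordinates of both signs, so each endpoint is attained for some $i$. As $q$ and $s$ vary, the endpoints cover the rationals in $J_O(t')$. Hence $t'$ is good.

Since $1-t'=(1-\gamma)(1-t)$, there are good values of $t$ arbitrarily close to $1$. This proves Step~1.

\smallskip
\textbf{Step 2.} \emph{The value $(\rho,+1)$ is neutral on $O$ for $u(O)<\rho<1$, and $(\rho,-1)$ is neutral on $O$ for $-1<\rho<u(O)$.}

For $0<s<1$ and $i\in[N]$, the point $((1-s)u+se_i,\ e_i)$ takes on $O$ only the two values
\[
\bigl((1-s)u(O)+s,\ +1\bigr)\qquad\text{and}\qquad\bigl((1-s)u(O)-s,\ -1\bigr).
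\]
As $O$ is anchored, $\zeta_j(O)\in\B$ for some $j$. So one of these values is neutral by Step~1, and the point is reachable. Letting $i$ and $s$ vary proves Step~2.

\smallskip
\textbf{Step 3.} \emph{The dictators are reachable.}

Order the coordinates so that a block $B$ of odd size comes last, and let $k$ be the last coordinate. For a nonempty final segment $R$ of this order, let $u_R$ be the uniform probability vector on $R$. With $\varepsilon=1/(2N)$, put
\[
\sigma_R=\bigl(\varepsilon u_R+(1-\varepsilon)e_k,\ e_k\bigr).
\]
If $x_k=+1$, then the first component of $\sigma_R(x)$ is at least $1-1/N$, whereas $u(O)\le1-2/N$. The case $x_k=-1$ is symmetric. So, by the previous steps, all values of $\sigma_R$ on $O$ are neutral, except possibly $(1,1)$ and $(-1,-1)$. The value $(b,b)$ is attained on $O$ exactly when some $x\in O$ equals $b$ throughout $R$.

Shrink $R$ from $[N]$ to $\{k\}$, one coordinate at a time. We claim that the two exceptional values are never first attained on $O$ at the same $R$. If $R\supseteq B$, then at most one is attained at all, since the sum over $B$ is constant on $O$. If $R\subsetneq B$, then $(b,b)$ is attained for the first time exactly when the inputs in $O$ have precisely $|R|$ entries equal to $b$ in $B$. This cannot hold for both signs, because $|B|$ is odd.

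By~\eqref{eq:rule} and induction, every $\sigma_R$ is reachable. The last one is the $k$th dictator, so on each orbit at least one of $(1,1)$ and $(-1,-1)$ is neutral. Dictators take no other values, so~\eqref{eq:rule} applies to all of them.
\end{proof}

\subsection{Hiding the Dictators}

By Lemma~\ref{lem:reach}, we can fix a chain $\tau_0,\dots,\tau_T$ that contains all dictators. Let $\Sigma$ be the finite set of all $G$-translates of its points. Let $V$ be the finite set of values that these points take on $\B^N$. For a word $\omega\in\Sigma^n$, write
\[
\omega(x)=(\omega_1(x),\dots,\omega_n(x))\in V^n.
\]
We call $\omega$ \emph{complete} if every dictator occurs in it.

\begin{lem}\label{lem:sym}
For every $r$ there is $n$ such that for each $\chi:V^n\to[r]$ there is a complete word $\omega\in\Sigma^n$ for which $x\mapsto\chi(\omega(x))$ is constant on each orbit.
\end{lem}

We need some notation for the proof. Let $S_O^t\subseteq V$ be the set of values taken by $\tau_0,\dots,\tau_t$ on the orbit $O$. A function on $V^d$ is \emph{$S$-insensitive} if it does not change when an argument in $S$ is replaced by another element of $S$. A \emph{$d$-pattern} $\pi$ is a word made of points of $\Sigma$ and of $d$ variables, each of which occurs at least once. For $\nu\in V^d$, we obtain the word $\pi(x;\nu)$ over $V$ by replacing each point $\sigma$ with $\sigma(x)$ and the $i$th variable with $\nu_i$.

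\begin{claim}\label{claim:step}
For all $1\le t\le T$ and all $d,r\geq1$ there is $\ell$ with the following property. Suppose that each orbit $O$ has an $S_O^{t-1}$-insensitive function $\varphi_O:V^\ell\to[r]$. Then there is a $d$-pattern $\pi$ of length $\ell$ such that, for each $O$, the function $\nu\mapsto\varphi_O(\pi(x;\nu))$ is the same for all $x\in O$ and is $S_O^t$-insensitive.
\end{claim}

\begin{proof}
\textbf{Case 1,} $d=1$.

The set $S_O^t\setminus S_O^{t-1}$ has at most one element. If it has one, call it $\lambda_O$, and let $c_O$ be the number of $g\in G$ with $(g\tau_t)(x)=\lambda_O$. This number is the same for all $x\in O$, and $1\le c_O\le|G|$. If the set is empty, let $c_O=0$ and choose $\lambda_O\in V$ arbitrarily.

Put $D=|G|!$. By van der Waerden's theorem~\cite{GRS}, there is $W$ such that any coloring of $[W]$ with $r^{2^N}$ colors has a monochromatic progression with $D+1$ terms. Put $K=W(|G|+1)$.

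For $E\subseteq[\ell]$ with $|E|\le K$ and $\eta\in V^{|E|}$, consider the value of $\varphi_O$ on the word that has $\eta$ in the positions $E$, in order, and $\tau_0(O)$ elsewhere. Color $E$ by the list of these values over all $O$ and $\eta$. If $\ell$ is large, Ramsey's theorem gives a set $H$ of size $K$ whose subsets are colored according to their size alone. For $E\subseteq H$ the value above thus depends only on $O$ and $\eta$, and we denote it by $\varphi_O[\eta]$. We write $\lambda^j$ for the word with $j$ copies of $\lambda$.

Color $a\in[W]$ by the list $(\varphi_O[\lambda_O^{ac_O}])_O$, and take a monochromatic progression $a,a+h,\dots,a+Dh$. Define $\pi$ as follows.
\begin{itemize}
\item The first $a|G|$ positions of $H$ hold $a$ copies of the list $(g\tau_t)_{g\in G}$.
\item The next $Dh$ positions of $H$ hold the variable.
\item All other positions hold $\tau_0$.
\end{itemize}

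Let $x\in O$. Among the first $a|G|$ positions of $H$, exactly $ac_O$ receive the new value $\lambda_O$, and the rest receive values in $S_O^{t-1}$. By insensitivity we may replace the latter with $\tau_0(O)$. Hence
\[
\varphi_O(\pi(x;\nu))=\varphi_O[\lambda_O^{ac_O}\,\nu^{Dh}],
\]
which does not depend on $x$. If $\nu\in S_O^{t-1}$, then insensitivity shows that this equals $\varphi_O[\lambda_O^{ac_O}]$. If $c_O>0$ and $\nu=\lambda_O$, it equals $\varphi_O[\lambda_O^{a'c_O}]$ with $a'=a+(D/c_O)h$. Since $a'$ lies in the progression, this is again $\varphi_O[\lambda_O^{ac_O}]$. So the function is constant on $S_O^t$.

\smallskip
\textbf{Case 2,} $d>1$.

We use the product argument familiar from Shelah's proof of the Hales--Jewett theorem~\cite{She}. Choose $\ell_1,\dots,\ell_d$ in this order, where $\ell_i$ is given by Case~1 for
\[
r^{|V|^{\ell_1+\dots+\ell_{i-1}+d-i}}
\]
colors. Put $\ell=\ell_1+\dots+\ell_d$.

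We choose $1$-patterns $\pi_d,\dots,\pi_1$ in this order, with $\pi_i$ of length $\ell_i$. Suppose that $\pi_{i+1},\dots,\pi_d$ have been chosen so that
\[
\varphi_O\bigl(y^1,\dots,y^i,\ \pi_{i+1}(x;\nu_{i+1}),\dots,\pi_d(x;\nu_d)\bigr),\qquad y^j\in V^{\ell_j},
\]
is independent of $x\in O$ and is $S_O^t$-insensitive in $\nu_{i+1},\dots,\nu_d$. Regard this expression as a coloring of $y^i$, whose color is the resulting function of $y^1,\dots,y^{i-1},\nu_{i+1},\dots,\nu_d$. This coloring is $S_O^{t-1}$-insensitive. Case~1 gives a pattern $\pi_i$ that continues the induction. Finally, let $\pi$ be the concatenation of $\pi_1,\dots,\pi_d$, with distinct variables.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sym}]
Put $d_T=N$. For $t=T,\dots,1$, let $d_{t-1}$ be the length given by Claim~\ref{claim:step} for $t$, $d_t$ and $r$. Let $n=d_0$.

Each $S_O^0$ has one element, so any $\chi:V^n\to[r]$ is $S_O^0$-insensitive. Start with $\varphi_O=\chi$, and apply the claim for $t=1,\dots,T$ in turn, each time to the functions produced by the previous application. Substitute each pattern for the variables of the one before it. The result is an $N$-pattern $\pi$ of length $n$ such that
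\[
\chi(\pi(x;\nu))=\psi_O(\nu)\qquad\text{for all }x\in O,
\]
where $\psi_O$ is $S_O^T$-insensitive.

Form $\omega$ by replacing the $i$th variable of $\pi$ with the $i$th dictator. This word is complete. All values of dictators on $O$ lie in $S_O^T$. So $\chi(\omega(x))=\psi_O(\tau_0(O),\dots,\tau_0(O))$ for every $x\in O$.
\end{proof}

\section{Singleton Algorithms on the Boolean Domain}\label{sec:single}

Fix $\Gamma$, $m$, $L$, and one of the two settings of Section~\ref{sec:ramsey}. In either setting, put
\[
w(x)=(\ip ux,\ip{\zeta_1}x).
\]
This function is constant on orbits. Let $Y$ be its set of values on $\B^N$, and take $n$ from Lemma~\ref{lem:sym} with $r=2^{|Y|}$.

We define an instance $\Psi$ of $\PCSP(\Gamma)$ whose variables are elements of $Y\times V^n$. Take a complete word $\omega\in\Sigma^n$, a pair $(P,Q)\in\Gamma$, and a matrix $M$ with $N$ columns from $P$ and rows $M_1,\dots,M_k$. For every such choice, $\Psi$ has a constraint of type $(P,Q)$ on the variables
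\[
\bigl(w(M_1),\omega(M_1)\bigr),\ \dots,\ \bigl(w(M_k),\omega(M_k)\bigr).
\]
We call the columns of $M$ the \emph{marked} tuples of this constraint. If a constraint arises in several ways, we keep one of them.

\begin{lem}\label{lem:extract}
If $\Psi$ is weakly satisfiable, then $\Gamma$ has an $N$-ary polymorphism that is constant on each orbit.
\end{lem}

\begin{proof}
Let $\alpha$ satisfy the weak constraints, and extend it arbitrarily to all of $Y\times V^n$. Color $y\in V^n$ by the function $\alpha(\cdot,y):Y\to\B$. Take the complete word $\omega$ given by Lemma~\ref{lem:sym}, and put $f(x)=\alpha(w(x),\omega(x))$. The constraints of $\Psi$ for the word $\omega$ say that $f$ is a polymorphism. On each orbit both $w(x)$ and the color of $\omega(x)$ are constant, so $f$ is constant too.
\end{proof}

\begin{lem}\label{lem:accept}
The instance $\Psi$ has a relaxed solution supported on the marked tuples. Moreover, for each constraint $C$ and each marked tuple $a$ of $C$, it has a solution supported on the marked tuples with $q_C(a)=1$. This is an LP solution in the linear setting, and a relaxed solution in the mixed setting.
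\end{lem}

\begin{proof}
Fix a position $t\in[n]$. To the constraint arising from $\omega$ and $M$, assign the image of the point $\omega_t$ under the map that sends $i$ to the $i$th column of $M$. That is, add up the weights of equal columns. The support condition is preserved.

The value that this constraint gives to its $j$th variable is $\omega_t(M_j)$. This is the $t$th entry of the word in that variable's name, so all constraints agree on it. We thus obtain a solution of the stated kind, supported on the marked tuples.

Now let $a$ be the $i$th column of the matrix of $C$. The word of $C$ is complete, so it has the $i$th dictator at some position $t$. The solution for that position has $q_C(a)=1$.

For the first statement, apply the same construction to $(u,\zeta_1)$ in place of $\omega_t$. Its values agree across constraints because $w(M_j)$ is part of the variable's name.
\end{proof}

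\begin{proof}[Proof of Theorem~\ref{thm:clap}]
Every instance accepted by CLAP is accepted by BLP+AIP. So if BLP+AIP solves $\PCSP(\Gamma)$, then so does CLAP.

Conversely, suppose that CLAP solves $\PCSP(\Gamma)$. Take $m=1$ and any $L$, and use the linear setting. Add to $\Psi$ one constraint $C_0$ on fresh variables, and mark all its tuples. Solutions for $\Psi$ and for $C_0$ can be combined freely. By Lemma~\ref{lem:accept} and induction on the deletions, no marked tuple is ever deleted. The final test of CLAP then succeeds: fix $C_0$ to any tuple, and use the relaxed solution of $\Psi$ from Lemma~\ref{lem:accept}.

So CLAP accepts, and $\Psi$ is weakly satisfiable. Lemma~\ref{lem:extract} gives an $(L+1,L)$-block-symmetric polymorphism. As $L$ was arbitrary, BLP+AIP solves $\PCSP(\Gamma)$ by Theorem~\ref{thm:bgwz}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:anchor}]
Assume a), take any $m$ and $L$, and use the mixed setting. By Lemma~\ref{lem:accept}, singleton BLP+AIP never deletes a marked tuple of $\Psi$, so it accepts. Thus $\Psi$ is weakly satisfiable, and Lemma~\ref{lem:extract} gives an $(m,L)$-anchored polymorphism. This proves c).

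Lemma~\ref{lem:round} shows that c) implies b).

Finally, suppose that singleton BLP+AIP accepts an instance. For a variable $v$, choose a constraint $C$ containing $v$ and a tuple $a$ in its final list. Some relaxed solution has $q_C(a)=1$. The support condition forces $z_C(a)=1$ and makes all other entries of $z_C$ vanish, so $z(v)\in\B$. Hence anchored BLP+AIP also accepts the instance, and b) implies a).
\end{proof}

\begin{rem}
The proofs use only that the \emph{strict} relations are Boolean. Theorems~\ref{thm:clap} and~\ref{thm:anchor} also hold when the weak relations are over any finite domain $D$; one takes $r=|D|^{|Y|}$ in the construction of $\Psi$.
\end{rem}

\end{document}
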